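# Absolute Stability with a Single Time-Varying Nonlinearity Is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the continuous-time absolute stability problem of Lur'e, in which a single-input single-output linear system is in feedback with one time-varying nonlinearity in the sector $(0,\infty)$. Equivalently, we consider switched systems $\dot x=(A_0+v(t)B)x$ with $B$ of rank one and an arbitrary positive gain $v(\cdot)$. We prove that no algorithm decides absolute stability from rational data. This holds even when the dimension, the state matrix and the input vector are fixed, and every constant gain is stabilizing. As a consequence, no effectively checkable class of Lyapunov functions, and no other effectively checkable criterion, is both necessary and sufficient for absolute stability.

## 1 Introduction

A compact set $\mathbf A$ of square matrices defines the linear switched system $\dot x=A(t)x$, where $A(\cdot)$ is any measurable function with values in $\mathbf A$. The set $\mathbf A$ is *uniformly stable* if all trajectories satisfy $\|x(t)\|\le C\|x(0)\|$ with a common constant $C$. It is *globally uniformly exponentially stable* (**GUES**) if they satisfy $\|x(t)\|\le Ce^{-\lambda t}\|x(0)\|$ with common $C,\lambda>0$. Both properties depend only on the convex hull of $\mathbf A$.

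Mason, Boscain and Chitour [11] proved that every GUES system has a homogeneous polynomial common Lyapunov function (CLF) with strictly negative derivative along each mode (see also [13]). They also proved that its degree cannot be bounded, even for two matrices in the plane. They then asked for explicit families of functions that are sufficient to check stability. They constructed one for planar pairs and left higher dimensions open.

The purpose of such a family is to give an exact stability test. In this paper we show that no such test exists for the oldest problem of the subject.

### 1.1 Switched Systems with a Single Nonlinearity

Consider the system of indirect control that goes back to Lur'e and Postnikov [9] (see also [1]):
$$
\dot z=Az+bu,\qquad \dot\xi=u,\qquad \sigma=2\xi-c^Tz,\qquad u=-\varphi(t,\sigma). \tag{1}
$$
Here $z\in\mathbb R^n$, the variables $\xi,\sigma,u$ are scalar, and $A$ is Hurwitz. The coefficient $2$ is a normalization. The function $\varphi$ is measurable in $t$ and continuous in $\sigma$. It is only known to satisfy $\sigma^2/k\le\sigma\varphi(t,\sigma)\le k\sigma^2$ for some $k\ge1$.

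Set
$$
x=\begin{pmatrix}\xi\\ z\end{pmatrix},\quad A_0=\begin{pmatrix}0&0\\0&A\end{pmatrix},\quad \bar b=\begin{pmatrix}1\\ b\end{pmatrix},\quad \bar c=\begin{pmatrix}2\\-c\end{pmatrix},\quad B=-\bar b\,\bar c^{\,T}.
$$
Putting $v=\varphi/\sigma$, we see that the solutions of (1), as $\varphi$ varies, are the trajectories of
$$
\dot x=(A_0+v(t)B)\,x,\qquad v(t)\in[1/k,k]. \tag{2}
$$

**Definition 1.** System (1) is *absolutely stable* (in the sector $(0,\infty)$) if (2) is GUES for every $k\ge1$.

**Problem P.** Find an effective necessary and sufficient condition on $(A,b,c)$ for absolute stability.

### 1.2 Known Criteria and Obstructions

The classical frequency-domain criteria [1, 15] are sufficient conditions. Exact conditions come from the study of the worst trajectory [2, 16], and they are explicit in dimension two [5, 10]. In dimension three, stability under periodic switching implies GUES [4]. This implication fails for general switched systems in dimension four [14]. Further obstructions to simple classes of Lyapunov functions are given in [12].

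On the algorithmic side, Gurvits and Olshevsky [7] proved that stability of continuous-time switched systems is NP-hard. Blondel and Tsitsiklis [3] proved that boundedness of all products of two matrices is undecidable. Stability of polynomial vector fields was recently shown to be undecidable [8, 17].

These reductions write a combinatorial problem into general matrices or vector fields. This cannot be done for (2), where the switching acts through one scalar channel and the only data are those of one scalar transfer function. We know of no published undecidability result for this class.

### 1.3 Main Results

Problem **P** has no solution.

**Theorem 1.** *There exist an integer $n$, a Hurwitz matrix $A\in\mathbb Q^{n\times n}$ and a vector $b\in\mathbb Q^n$ such that no algorithm decides, given $c\in\mathbb Q^n$, whether (1) is absolutely stable. The set of $c\in\mathbb Q^n$ for which (1) is absolutely stable is not even recursively enumerable.*

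The same construction gives the following statement about two modes.

**Theorem 1bis.** *Uniform stability of a pair $\{A_0,B\}$ of rational matrices is undecidable, even if $A_0$ is fixed and $B$ has rank one.*

Call *instance* a list $M_1,\dots,M_5$ of $3\times3$ integer matrices. It is *solvable* if some product of these matrices, with repetitions allowed, has zero upper left entry. Solvability is undecidable [6]. Since the solvable instances can be enumerated, the unsolvable ones cannot. Both theorems therefore follow from the next one.

**Theorem 2.** *There are $n,A,b$ as above and a computable map from instances to vectors $c\in\mathbb Q^n$ with the following properties.*

**i)** *If the instance is unsolvable, then (1) is absolutely stable and $\{A_0,B\}$ is uniformly stable.*

**ii)** *If the instance is solvable, then for some $k$ a periodic gain with values in $\{1/k,k\}$ produces an exponentially growing solution of (2). Moreover, $\{A_0,B\}$ is not uniformly stable.*

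**iii)** *In both cases $A_0+vB$ is Hurwitz for every constant $v>0$.*

Thus every sound criterion whose certificates can be enumerated and checked misses some absolutely stable rational system. We give two specific consequences.

**Corollary 1.** *There is a rational absolutely stable system (1), with $\{A_0,B\}$ uniformly stable, for which no positive definite, locally Lipschitz, semialgebraic function is non-increasing along both $A_0$ and $B$.*

This excludes, for instance, piecewise polynomial functions on polyhedral cones, whatever their degree and number of pieces. By [11], the same system has a polynomial CLF on each compact sector $[1/k,k]$.

**Corollary 2.** *For $A,b$ as in Theorem 1, let $k^*(c)$ be the infimum of the $k\ge 1$ for which (2) is not GUES. No computable function of $c\in\mathbb Q^n$ bounds all the finite values of $k^*(c)$ from above.*

The proof of Theorem 2 goes as follows. A short burst of high gain resets $\sigma$ to zero. In (1), an isolated reset changes the sign of $\xi$ and preserves its modulus. Stability is then decided by the weak interactions between distant resets. To first order, these form an alternating sum of values of the impulse response $c^Te^{tA}b$.

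We choose this response so that the sum can be negative only if the resets follow one periodic pattern, on an arbitrarily long time scale. The small displacements of the resets from the pattern carry a matrix computation. The last step, in which one amplifying product is repeated to produce instability, is as in [3].

**Remark 1.** With the output $y=\sigma-u$, the feedback $u=-\frac{v}{1+v}\,y$ is the same as $u=-v\sigma$. Hence Theorem 1 also holds for the bounded sector $(0,1)$ if direct feedthrough is allowed. We do not settle the case of a strictly proper linear part with a bounded sector, nor that of time-invariant nonlinearities. Our dimension $n$ is very large, and we have not tried to reduce it.

### 1.4 Structure of the Paper

Section 2 reduces absolute stability to an inequality for sequences of resets. Section 3 builds an undecidable positivity problem, and Section 4 encodes it in an impulse response. Theorem 2 is proved in Section 5 and the corollaries in Section 6. The appendix contains the proof of Proposition 1.

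Throughout, a *window* is a nonempty finite set $I$ of consecutive integers. For a sequence $(t_l)$ we write $t_I=\sum_{l\in I}t_l$, and likewise $\delta_I$ and $\nu_I$. A constant is *absolute* if it does not depend on the instance.

## 2 Reduction to Sequences of Resets

In this section we assume:

**(H1)** $A$ is Hurwitz, $(A,b)$ is controllable, and $c^Tb=1$.

Put $f(t)=c^Te^{tA}b$, so that $f(0)=1$. Since $\bar c^{\,T}\bar b=1$, the matrix $\Pi=\mathrm{Id}+B$ satisfies
$$
\Pi^2=\Pi,\qquad \bar c^{\,T}\Pi=0,\qquad \Pi\bar b=0,\qquad e^{sB}=e^{-s}\,\mathrm{Id}+(1-e^{-s})\Pi. \tag{3}
$$
We call $\Pi$ the *reset*. Let $e_0$ be the state $\xi=1$, $z=0$. For a sequence of *gaps* $\mathbf t=(t_1,\dots,t_K)\in[0,\infty)^K$, with $K\ge0$, define
$$
\Gamma(\mathbf t)=e_0^T\,\Pi e^{t_KA_0}\Pi\cdots \Pi e^{t_1A_0}\Pi\,e_0 .
$$

**Proposition 1.** *Assume* **(H1)**. *If $|\Gamma(\mathbf t)|\le1$ for every $\mathbf t$, the conclusions of Theorem 2 i) hold. Otherwise, those of Theorem 2 ii) hold.*

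The resets occur at the times $T_0=0$ and $T_k=t_1+\dots+t_k$. Let $\xi_k$ be the value of $\xi$ after the reset of index $k$. Set $\xi_{-1}=1$ and $w_k=\xi_k-\xi_{k-1}$. Then $\xi_0=-1$ and $\xi_K=\Gamma(\mathbf t)$.

A reset moves the state along $\bar b$, so the state after reset $k$ is
$$
x_k=\Big(\xi_k,\ \sum_{j\le k}w_je^{(T_k-T_j)A}b\Big).
$$
The relation $\bar c^{\,T}x_k=0$ reads
$$
2\xi_k=\sum_{j\le k}w_jf(T_k-T_j),\qquad\text{that is,}\qquad \xi_k+\xi_{k-1}=\sum_{j<k}w_jf(T_k-T_j). \tag{4}
$$

We shall use responses of the following form.

**(H2)** $f(t)=e^{-\Lambda t}+\varepsilon g(t)$, where $\Lambda\ge1$, $0<\varepsilon\le1$, $g(0)=0$, and $|g^{(i)}(t)|\le C_1e^{-t}$ for $0\le i\le3$.

For such responses, only long gaps matter.

**Lemma 1.** *For every $L$ there is $\varepsilon_0>0$, depending only on $L,\Lambda,C_1$, with the following property. If $\varepsilon\le\varepsilon_0$ and $|\Gamma|>1$ for some sequence, then $|\Gamma|>1$ for a sequence whose gaps are all at least $L$.*

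**Proof.** Take $\mathbf t$ with $|\Gamma(\mathbf t)|>1$ and $K$ minimal. Then $K\ge1$. Fix $l\in\{1,\dots,K\}$. For $l\le i\le K$, put
$$
p_i=e_0^T\Pi e^{t_KA_0}\Pi\cdots e^{t_{i+1}A_0}\Pi,\qquad \eta_i=p_ie_0=\Gamma(t_{i+1},\dots,t_K).
$$
Also put $p_{K+1}=e_0^T$, $\eta_{K+1}=1$ and $t_{K+1}=0$.

We have $p_i=p_{i+1}e^{t_{i+1}A_0}+\omega_i\bar c^{\,T}$ for a scalar $\omega_i$. Multiplying by $e_0$ gives $2\omega_i=\eta_i-\eta_{i+1}$. By minimality of $K$, we have $|\xi_j|\le1$ for $j<l$ and $|\eta_i|\le1$ for $i\ge l$. So every sum of consecutive $w_j$ with $j<l$, or of consecutive $\omega_i$ with $i\ge l$, has modulus at most $2$.

Write $\xi=\xi_{l-1}$, $\eta=\eta_l$, $a_j=T_{l-1}-T_j$ and $a'_i=T_i-T_l$. Then $p_l=(\eta,\,-\sum_{i\ge l}\omega_ic^Te^{a'_iA})$. If the gap $t_l$ is replaced by $\tau$, the value of $\Gamma$ becomes
$$
\Gamma_l(\tau)=p_le^{\tau A_0}x_{l-1}=\xi\eta-\sum_{j<l\le i}w_j\omega_if(\tau+a_j+a'_i).
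$$
By (4) and $p_l\bar b=0$, we also have $2\xi=\sum_j w_jf(a_j)$ and $\eta=\sum_i\omega_if(a'_i)$.

In these three sums, substitute
$$
g(a)=-\int_a^\infty g'(s)\,ds,\qquad g(\tau+a+a')=\int_a^\infty\!\!\int_{a'}^\infty g''(\tau+s+s')\,ds'\,ds,
$$
and exchange sums and integrals. Only sums of consecutive $w_j$ or $\omega_i$ appear. Hence the contributions of $\varepsilon g$, and their $\tau$-derivatives, are $O(\varepsilon)$ uniformly in $K$. The contribution of $e^{-\Lambda t}$ to the double sum factorizes. We obtain
$$
\Gamma_l(\tau)=\xi\eta\,(1-2e^{-\Lambda\tau})+R(\tau),\qquad |R|+|R'|\le C\varepsilon,
$$
where $C$ depends only on $\Lambda$ and $C_1$.

Since $|\Gamma_l(t_l)|>1$, both $|\xi\eta|$ and $|1-2e^{-\Lambda t_l}|$ are at least $1-C\varepsilon$. Suppose that $e^{-\Lambda t_l}\ge1/2$. For small $\varepsilon$, the function $-\operatorname{sign}(\xi\eta)\,\Gamma_l$ then exceeds $1$ at $t_l$ and has negative derivative on $[0,t_l]$. Hence $|\Gamma_l(0)|>1$. Since $\Pi^2=\Pi$, this contradicts the minimality of $K$.

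Therefore $2e^{-\Lambda t_l}\le C\varepsilon$, which gives $t_l\ge L$ for small $\varepsilon$. $\square$

For long gaps, $\Gamma$ is governed by the *energy*
$$
E(\mathbf t)=\sum_{I\subset\{1,\dots,K\}}(-1)^{|I|+1}f(t_I),
$$
where the sum runs over windows.

**Lemma 2.** *If $|f(t_I)|\le10^{-|I|}$ for all windows, then $\Gamma(\mathbf t)\neq0$ and*
$$
\big|\log|\Gamma(\mathbf t)|+2E(\mathbf t)\big|\le C\sum_I16^{|I|}f(t_I)^2,
$$
*where $C$ is a numerical constant, independent of $K$.*

**Proof.** Put $a_k=(-1)^{k+1}\xi_k$ and $f_{jk}=f(T_k-T_j)$. Then $a_{-1}=a_0=1$, and (4) becomes
$$
u_k:=\frac{a_k}{a_{k-1}}-1=\sum_{j<k}(-1)^{k-j}f_{jk}\,\frac{a_j+a_{j-1}}{a_{k-1}}.
$$
Let $r_k=\sum_{j<k}2^{k-j}|f_{jk}|$, so that $r_k\le1/4$.

We claim that $|u_k|\le2r_k\le1/2$. If this holds for all indices below $k$, then $0<a_{j-1}/a_{k-1}\le2^{k-j}$ for $j\le k$, and the bound for $u_k$ follows. Telescoping now gives
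$$
\Big|\frac{a_j+a_{j-1}}{a_{k-1}}-2\Big|\le4\cdot2^{k-j}\sum_{i=j}^{k-1}r_i .
$$
Since $|\log(1+u)-u|\le u^2$ for $|u|\le1/2$, we get
$$
|\log a_K+2E|\le4\sum_kr_k^2+4\sum_{j\le i<k}2^{k-j}|f_{jk}|\,r_i .
$$
We conclude with the inequality $2^{k-j}|f_{jk}|r_i\le8^{k-j}f_{jk}^2+2^{j-k}r_i^2$ and the Cauchy–Schwarz bound $r_k^2\le\sum_{j<k}8^{k-j}f_{jk}^2$. $\square$

## 3 An Undecidable Positivity Problem

### 3.1 Sums over Windows

**Lemma 3.** *From an instance one can compute a rational form $\mathcal P$ of degree $14$ on $\mathbb R^5\times\mathbb R^5$ such that the instance is unsolvable if and only if*
$$
\sum_{j\in\mathbb Z}\mathcal P(y_{j-1},y_j)\ge0\quad\text{for every finitely supported sequence }(y_j).
$$

**Proof.** Choose an integer $Q\ge2\max(1,\|M_1\|,\dots,\|M_5\|)$. Write $y=(u,a,h)\in\mathbb R^3\times\mathbb R\times\mathbb R$, and let $e_1=(1,0,0)^T$. Define the linear maps
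$$
\begin{aligned}
\mathcal L_0(y,y')&=(u'-a'e_1,\ h'),\\
\mathcal L_i(y,y')&=(u'-M_iu/Q,\ a'-a/Q,\ h'),\qquad 1\le i\le5,\\
\mathcal L_6(y,y')&=(e_1^Tu,\ h'-a,\ u',\ a').
\end{aligned}
$$
Their kernels describe the start, one step, and the successful end of a computation. With Euclidean norms, set
$$
\mathcal P(y,y')=8^{14}\prod_{i=0}^6\|\mathcal L_i(y,y')\|^2-(h')^{14}.
$$

Suppose that $e_1^TM_{i_r}\cdots M_{i_1}e_1=0$. Take $y_j=Q^{-j}(M_{i_j}\cdots M_{i_1}e_1,\,1,\,0)$ for $0\le j\le r$, take $y_{r+1}=(0,0,Q^{-r})$, and let all other $y_j$ vanish. Each consecutive pair lies in the kernel of some $\mathcal L_i$. The sum is therefore $-Q^{-14r}<0$.

Now suppose that the instance is unsolvable, and let $(y_j)$ be finitely supported. Let $\epsilon_j=\min_i\|\mathcal L_i(y_{j-1},y_j)\|$, attained at $i=i_j$. Put $\Delta_j=\sum_{r\ge0}2^{-r}\epsilon_{j-r}$. We claim that for every $j$ there are a real $\alpha$ and a possibly empty product $M$ of the $M_i$ such that
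$$
\|(u_j,a_j)-\alpha(Me_1,1)\|\le \Delta_j .
$$
For very negative $j$, take $\alpha=0$. The induction step has three cases.

- If $i_j=0$, take $\alpha=a_j$ and $M=\mathrm{Id}$.
- If $i_j=6$, take $\alpha=0$.
- Otherwise, replace the previous pair $(\alpha,M)$ by $(\alpha/Q,M_{i_j}M)$. The error is at most $\Delta_{j-1}/2+\epsilon_j=\Delta_j$.

If $i_j\ne6$, then $|h_j|\le\epsilon_j$. If $i_j=6$, apply the claim at $j-1$. Since $e_1^TMe_1$ is a nonzero integer, we get $|\alpha|\le\epsilon_j+\Delta_{j-1}$, and so $|h_j|\le2\epsilon_j+2\Delta_{j-1}$.

In all cases $|h_j|\le4\Delta_j$. Hence $\|h\|_{\ell^{14}}\le8\|\epsilon\|_{\ell^{14}}$, and the sum is nonnegative. $\square$

The energy $E$ only involves sums over windows, so we put Lemma 3 in that form. For a window $I\subset\mathbb Z$, let $\bar I$ be its image in $\mathbb Z_m=\mathbb Z/m\mathbb Z$. Such an image is called an *arc*.

**Proposition 2.** *There is an absolute integer $m\ge5$ such that, with $\gamma=1/(16m^2)$, the following holds. From an instance one can compute rational polynomials $\psi_S$ in one variable, indexed by the nonempty sets $S\subset\mathbb Z_m$. They have degree at most $26$ and coefficients in $[-1,1]$, and they satisfy*
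$$
\psi_S(0)=0,\qquad |\psi_S|\le\gamma^{m+2}\ \text{ on }[-4\pi m,4\pi m].
$$
*The functional*
$$
H(\delta)=\sum_{I\subset\mathbb Z,\ |I|\le m}\psi_{\bar I}(\delta_I),
$$
*defined on finitely supported real sequences, has these properties:*

**i)** *if the instance is unsolvable, then $H\ge0$;*

**ii)** *if it is solvable, there are $\delta^*$ and $c_*>0$ such that $H(\rho\delta^*)\le-c_*\rho^{14}$ for all small $\rho>0$.*

**Proof.** Fix once and for all rational linear forms $\ell_1,\dots,\ell_{r}$ on $\mathbb R^{10}$ whose fourteenth powers are a basis of the forms of degree $14$. After multiplying $\mathcal P$ by a positive rational, write $\mathcal P=\sum_i\beta_i\ell_i^{14}$ with $|\beta_i|\le1$.

Cut $\delta$ into consecutive cells $(y_j,s_j)\in\mathbb R^5\times\mathbb R^r$ of length $m_0=5+r$, and set
$$
H(\delta)=\sum_{j,i}\Big[\big(s_{ji}-\ell_i(y_{j-1},y_j)\big)^2+\beta_is_{ji}^{14}\Big]+C_2\sum_l\delta_l^{26}.
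$$
For real $s$ and $\ell$ we have $|s^{14}-\ell^{14}|\le(s-\ell)^2+49(s^{26}+\ell^{26})$. So $H(\delta)\ge\sum_j\mathcal P(y_{j-1},y_j)$ if the absolute integer $C_2$ is large enough. This gives i).

For ii), take a sequence $(y_j)$ with negative sum in Lemma 3, and set $s_{ji}=\ell_i(y_{j-1},y_j)$. The squares vanish, and the last term is $O(\rho^{26})$.

The only monomials of $H$ that involve more than one variable are products $\delta_i\delta_j$ with $0<j-i<2m_0$. These satisfy
$$
2\delta_i\delta_j=\delta_{[i,j]}^2-\delta_{[i+1,j]}^2-\delta_{[i,j-1]}^2+\delta_{[i+1,j-1]}^2,
$$
where an empty sum is zero. Thus $H$ is a sum of polynomials in the $\delta_I$ with $|I|\le2m_0$, and this decomposition is invariant under the shift by $m_0$.

Take $m=3m_0$. The polynomial attached to $I$ then depends only on $\bar I$. Put $\psi_S=0$ for all remaining sets $S$. Finally, multiply $H$ by a small positive rational to obtain the stated bounds. $\square$

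### 3.2 Forcing a Periodic Pattern

In $H$, each variable has a prescribed position modulo $m$. A switching signal need not respect these positions. We therefore add constant terms that penalize every other arrangement.

Put $\alpha=\gamma^3-\sum_{r=5}^m(-1)^{r+1}\gamma^r$, so that $\gamma^3/2\le\alpha\le\gamma^3$. For nonempty $S\subset\mathbb Z_m$, define
$$
F^0_S=\begin{cases}1&\text{if }|S|=1,\\ 1-\alpha&\text{if $S$ is an arc of size }2,\\ 2\gamma^3&\text{if $S$ is an arc of size }4,\\ \gamma^{|S|}&\text{otherwise,}\end{cases}
\qquad\qquad F_S(\delta)=F_S^0+(-1)^{|S|+1}\psi_S(\delta).
$$
Note that $\gamma^{|S|}\le F^0_S\le 1$. Let $F^0_r$ be the value on arcs of size $r$. By the choice of $\alpha$,
$$
\sum_{r=1}^m(-1)^{r+1}F_r^0=0. \tag{5}
$$

A *word* is a finite nonempty sequence of *letters* $(S_l,\delta_l)$, with $\emptyset\ne S_l\subset\mathbb Z_m$ and $|\delta_l|\le\pi$. A letter is *simple* if $|S_l|=1$. A window $I$ is *free* if the sets $S_l$, $l\in I$, are pairwise disjoint. In that case $|I|\le m$, and we write $S_I$ for their union. The energy of a word is
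$$
\mathcal E=\sum_{I\text{ free}}(-1)^{|I|+1}F_{S_I}(\delta_I).
$$
A *run* is a word whose sets are $\{i\},\{i+1\},\{i+2\},\dots$ or $\{i\},\{i-1\},\{i-2\},\dots$.

**Proposition 3.** **i)** *If the instance is unsolvable, every word with $s$ non-simple letters satisfies $\mathcal E\ge\frac18\gamma^m\max(1,s)$.*

**ii)** *For any instance, suppose that $S_l=\{l\bmod m\}$ and that $\delta_l=0$ for the first $m$ and the last $m$ letters. Then $\mathcal E\le2+H(\delta)$, where $\delta$ is extended by zero.*

**Proof.** *Runs.* In a run, the free windows are exactly those of length at most $m$. Let $e(K)$ be the contribution of the constants $F^0_S$ to a run of $K$ letters. Then
$$
e(K)-e(K-1)=\sum_{r\le\min(K,m)}(-1)^{r+1}F_r^0 .
$$
This increment equals $1$, $\alpha$ and $\alpha+\gamma^3$ for $K=1,2,3$. By (5), its modulus is at most $\gamma^{K+1}$ for $K\ge4$. Hence $e(1)=1$, and $1+\alpha\le e(K)\le2$ for $K\ge2$.

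Reverse the run if necessary, and index it so that $S_l=\{l\bmod m\}$. The polynomials $\psi_S$ contribute $H(\delta)$, minus the terms of the windows that meet the run without being contained in it. Under the assumptions of ii) these terms vanish, which proves ii).

In general there are at most $2m^2$ such windows, and their total is at most $2m^2\gamma^{m+2}\le\alpha/4$ in modulus. From now on the instance is unsolvable. A run of $K$ letters then has energy at least $e(K)-\alpha/4$.

*Pieces.* Cut the word between every two consecutive letters, unless both are simple and adjacent in $\mathbb Z_m$. Each resulting *piece* is either one non-simple letter, or a walk in $\mathbb Z_m$ with steps $\pm1$. The number $F^0_{S_l}$ is the same for all letters of a piece, and we call it the *weight* of the piece.

We show that the energy of a piece is at least half of its weight. This is clear for a non-simple letter and for a run. Any other piece is a walk made of $r\ge2$ maximal runs. Each of these has at least two letters, and consecutive ones share one letter. Every free window of the walk lies in one of these runs. So its energy is at least
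$$
r(1+3\alpha/4)-(r-1)(1+\gamma^{m+2})\ge1 .
$$

*Windows meeting several pieces.* Let $I$ be a free window of this kind, and choose $l\in I$ with $|S_l|$ minimal. The set $S_I$ is not a singleton or an arc of size $2$. If it is an arc of size $4$, then $|S_l|\le2$, so $F^0_{S_I}\le2\gamma F^0_{S_l}$. Otherwise $F^0_{S_I}=\gamma^{|S_I|}\le\gamma F^0_{S_l}$. In both cases
$$
|F_{S_I}(\delta_I)|\le3\gamma F^0_{S_l}.
$$
Charge this term to the piece containing $l$. The window contains an end of that piece, so each piece is charged at most $2m^2$ times. It therefore loses at most the fraction $6m^2\gamma=3/8$ of its weight.

Every piece keeps at least one eighth of its weight, hence at least $\gamma^m/8$. There are at least $\max(1,s)$ pieces, and i) follows. $\square$

## 4 Explicit Construction of the Linear Part

We will write each gap as $2\pi\nu+\delta$ with $\nu$ an integer. The divisibility properties of $\nu$ will select the set $S$ of a letter.

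Fix distinct primes $q_i$, $i\in\mathbb Z_m$, and let $D$ be their product. Set
$$
\mu_*=4mD,\qquad \mu_i=\mu_*+D/q_i,\qquad \mu(S)=\sum_{i\in S}\mu_i,\qquad \bar\mu=\mu(\mathbb Z_m).
$$
Then
$$
\mu_*<\mu_i\le\Big(1+\frac1{4m}\Big)\mu_*,\qquad m\mu_*\le\bar\mu\le2m\mu_* . \tag{6}
$$

For an integer $\nu$, let $S(\nu)=\{i:\ q_i\nmid\nu\}$. We have $S(\mu_i)=\{i\}$. We also have $S(\nu+\nu')\subset S(\nu)\cup S(\nu')$, with equality when the two sets on the right are disjoint.

Choose an integer $d>14$ such that
$$
(1+14/d)\,\mu_*<\mu_i\quad\text{for all }i. \tag{7}
$$
Then choose an integer $\kappa\ge4\bar\mu$ so large that $\theta=e^{-2\pi\kappa}$ satisfies
$$
64m^2\,\theta^{1/\bar\mu^2}\le\gamma^m/16. \tag{8}
$$
Set $\Lambda=\kappa/\mu_*\ge4m$, and $\lambda_S=\kappa/\mu(S)\ge4$ for $S\ne\emptyset$. All these constants are absolute.

Define the trigonometric polynomials
$$
\phi_i(t)=\Bigg(1-\Big(1-\frac1{q_i}\sum_{j=0}^{q_i-1}\cos\frac{jt}{q_i}\Big)^{2d}\Bigg)^{2d},\qquad \chi_S=\prod_{i\in S}(1-\phi_i)\prod_{i\notin S}\phi_i .
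$$
At $t=2\pi\nu$, the inner average equals $1$ if $q_i\mid\nu$ and $0$ otherwise. Therefore
$$
\chi_S(2\pi\nu+\delta)=\mathbf 1_{\{S(\nu)=S\}}+O(\delta^{2d}).
$$

Let $\Psi_S$ be the Taylor polynomial of degree $2d-1$ at $0$ of the function $y\mapsto e^{\lambda_S\arcsin y}F_S(\arcsin y)$. Its coefficients are rational, computable from the instance, and bounded by an absolute constant. Set
$$
g_1(t)=\sum_{S\neq\emptyset}e^{-\lambda_St}\chi_S(t)\,\Psi_S(\sin t),\qquad g(t)=e^{-t}(1-\cos t)^d+g_1(t),
$$
and let $f(t)=e^{-\Lambda t}+\varepsilon g(t)$. The absolute rational number $\varepsilon\in(0,1]$ is chosen in Section 5. Since $S(0)=\emptyset$, we have $g(0)=0$. So **(H2)** holds with an absolute $C_1$.

The function $f$ is a rational linear combination of functions $e^{-\lambda t}\cos\omega t$ and $e^{-\lambda t}\sin\omega t$. Here $(\lambda,\omega)$ ranges over a finite set of rational pairs with $\lambda\ge1$ and $\omega\ge0$, and this set does not depend on the instance. Let $A$ be block diagonal, with one block for each pair. The block and the corresponding part of $b$ are
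$$
(-\lambda)\ \text{ and }\ (1)\quad\text{if }\omega=0,\qquad\qquad \begin{pmatrix}-\lambda&-\omega\\ \omega&-\lambda\end{pmatrix}\ \text{ and }\ \begin{pmatrix}1\\0\end{pmatrix}\quad\text{if }\omega>0 .
$$
The entries of $e^{tA}b$ are exactly the functions above. Hence $f(t)=c^Te^{tA}b$ for a rational vector $c$ that is computable from the instance. These functions are linearly independent, so $(A,b)$ is controllable. Thus **(H1)** holds.

For $\nu\ge1$, put
$$
X(\nu)=e^{-2\pi\nu\lambda_{S(\nu)}}=\theta^{\,\nu/\mu(S(\nu))},
$$
with the conventions $X(\nu)=0$ if $S(\nu)=\emptyset$, and $F_\emptyset=0$.

**Lemma 4.** *If $t=2\pi\nu+\delta$ with $\nu\ge1$ and $|\delta|\le t/2$, then*
$$
|g_1(t)-X(\nu)F_{S(\nu)}(\delta)|\le Ce^{-2t}\delta^{2d},
$$
*with $C$ absolute.*

**Proof.** For $|\delta|\le1$ we have $\Psi_S(\sin t)=e^{\lambda_S\delta}F_S(\delta)+O(\delta^{2d})$. The claim then follows from the expansion of $\chi_S$ and from $\lambda_S\ge4$.

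For $|\delta|>1$ we bound the two terms separately. We have $|g_1(t)|\le Ce^{-4t}$. Since $2\pi\nu\ge t/2$, we have $X(\nu)\le e^{-2t}$. Finally, $|F_S(\delta)|\le C\delta^{26}\le C\delta^{2d}$. $\square$

## 5 Non-Existence of an Algorithm for Absolute Stability

In this section we prove Theorem 2.

### 5.1 The Value of $\Gamma$ for Long Gaps

Let $\mathbf t=(t_1,\dots,t_K)$ have all its gaps at least $L\ge2\pi$. Write $t_l=2\pi\nu_l+\delta_l$ with $|\delta_l|\le\pi$. Then $|\delta_I|\le t_I/2$ for every window. Set
$$
S_l=S(\nu_l),\qquad X_l=X(\nu_l),\qquad U_l=e^{-\Lambda t_l},\qquad W_l=U_l+\varepsilon e^{-t_l}\delta_l^{2d},
$$
and
$$
\mathcal W=\sum_lW_l,\qquad \mathcal X=\sum_{l:\,|S_l|\ge2}X_l .
$$

In this subsection, $C$ denotes absolute constants and $L$ is larger than an absolute constant. The symbol $o(1)$ denotes a quantity tending to $0$ as $L\to\infty$, **uniformly** in $K$, in $\mathbf t$, in the instance and in $\varepsilon\in(0,1]$.

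We have $X_l=o(1)$ and $W_l=o(1)$. If $S_l=\{i\}$, then $X_l\le CU_l^{\mu_*/\mu_i}$. By (6), this gives $X_l^{1+1/(2m)}=o(1)U_l$. Consequently
$$
\sum_lX_l^{1+1/(2m)}\le o(1)\Big(\sum_lU_l+\mathcal X\Big). \tag{9}
$$

Define the *level* of the gap $l$ as $\zeta_l=\nu_l/\mu(S_l)\in(0,\infty]$, so that $X_l=\theta^{\zeta_l}$. A *block* is a maximal window $J$ on which the level is finite and constant. Let $X_J$ be the common value of the $X_l$ on $J$. Let $\mathcal E(J)$ be the energy of the word $(S_l,\delta_l)_{l\in J}$.

**Proposition 4.** *We have*
$$
-\tfrac12\log|\Gamma(\mathbf t)|=\varepsilon\sum_JX_J\,\mathcal E(J)+\varepsilon\,\Xi+Z+o(1)(\mathcal W+\varepsilon\mathcal X), \tag{10}
$$
*where the sum runs over blocks, and*
$$
C^{-1}\mathcal W\le Z\le C\mathcal W,\qquad |\Xi|\le\frac{\gamma^m}{16}\sum_JX_J .
$$
*If $\{1,\dots,K\}$ is a single block, then $\Xi=0$.*

**Proof.** Call a window *short* if $|I|<4m$. Put $G_I=X(\nu_I)F_{S(\nu_I)}(\delta_I)$. Define $Z_I=f(t_I)-\varepsilon G_I$ for short windows, and $Z_I=f(t_I)$ for the others.

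*Step 1: the terms $Z_I$.* By Lemma 4,
$$
f(t_I)=\varepsilon G_I+e^{-\Lambda t_I}+\varepsilon e^{-t_I}(1-\cos\delta_I)^d+O\big(\varepsilon e^{-2t_I}\delta_I^{2d}\big). \tag{11}
$$
For $I=\{l\}$ this gives $C^{-1}W_l\le Z_I\le CW_l$. We claim that, for $r=|I|\ge2$,
$$
|Z_I|\le Cr^{2d}e^{-rL/2}\sum_{l\in I}W_l . \tag{12}
$$
The last three terms of (11) satisfy this bound, because $\delta_I^{2d}\le r^{2d}\max_{l\in I}\delta_l^{2d}$ and $t_I\ge t_l+(r-1)L$ for each $l\in I$.

It remains to bound $G_I$ when $r\ge4m$. Choose $l\in I$ with $\nu_l$ minimal. Using (6), $\Lambda\ge4m$ and $2\pi\nu_l\ge L/2$, we find
$$
X(\nu_I)\le e^{-2\pi\nu_l\Lambda r/(2m)}\le e^{-2\pi\nu_l\Lambda}\,e^{-2\pi\nu_l\Lambda r/(4m)}\le CU_le^{-rL/2}.
$$
Also $|F_{S(\nu_I)}(\delta_I)|\le Cr^{26}$. This proves (12).

Each index lies in at most $r$ windows of length $r$. Therefore $Z:=\sum_I(-1)^{|I|+1}Z_I$ satisfies the stated bounds, and
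$$
E(\mathbf t)=Z+\varepsilon\sum_{I\text{ short}}(-1)^{|I|+1}G_I .
$$
For short windows, $|F_{S(\nu_I)}(\delta_I)|\le2$.

*Step 2: short windows contained in a block $J$.* Let $\zeta$ be the level of $J$, so that $\nu_I=\zeta\sum_{l\in I}\mu(S_l)$.

If $I$ is free, then $S(\nu_I)=S_I$ and $X(\nu_I)=X_J$. The free windows therefore contribute exactly $X_J\,\mathcal E(J)$.

If $I$ is not free, then by (6)
$$
\sum_{l\in I}\mu(S_l)\ge\mu(S(\nu_I))+\mu_*\ge\Big(1+\frac1{2m}\Big)\mu(S(\nu_I)).
$$
So $X(\nu_I)\le X_J^{1+1/(2m)}$. By (9), all such windows together contribute $o(1)(\mathcal W+\varepsilon\mathcal X)$ to $E$.

*Step 3: the other short windows.* Let $\Xi$ be the sum of $(-1)^{|I|+1}G_I$ over the short windows contained in no block. If all levels in such a window are infinite, then $G_I=0$.

Otherwise, let $\zeta$ be the least level in $I$, attained in a block $J$ that meets $I$. The numbers $\nu_l-\zeta\mu(S_l)$, $l\in I$, are nonnegative, and at least one is positive. They are rational with denominator at most $\bar\mu$. Hence $\nu_I\ge\zeta\,\mu(S(\nu_I))+1/\bar\mu$, and
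$$
X(\nu_I)\le\theta^{1/\bar\mu^2}X_J .
$$
The window $I$ contains an end of $J$. So at most $2(4m)^2$ windows are assigned to each block. The bound on $\Xi$ now follows from (8).

*Step 4: from $E$ to $\Gamma$.* Since $|f(t)|\le Ce^{-t}$, Lemma 2 applies. Steps 2 and 3 show that $|G_I|\le2\max_{l\in I}X_l$ for every short window. Together with Step 1 and (9), this yields
$$
\sum_I16^{|I|}f(t_I)^2\le C\sum_l\big(W_l^2+\varepsilon^2X_l^2\big)=o(1)(\mathcal W+\varepsilon\mathcal X).
$$
This proves (10). $\square$

### 5.2 Unsolvable Instances

By Proposition 3 i) and the bound on $\Xi$,
$$
\sum_JX_J\,\mathcal E(J)+\Xi\ge\frac{\gamma^m}{16}\,\mathcal X .
$$
So the right-hand side of (10) is at least $(C^{-1}-o(1))(\mathcal W+\varepsilon\mathcal X)$. Hence there is an absolute $L_0$, independent of $\varepsilon$, such that $|\Gamma(\mathbf t)|\le1$ whenever all gaps are at least $L_0$.

We now fix a rational $\varepsilon>0$ small enough for Lemma 1 to apply with $L=L_0$, and such that $\varepsilon(1+\Lambda)C_1\le1/2$. This choice does not depend on the instance, so the map from instances to $c$ is computable.

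By Lemma 1, $|\Gamma(\mathbf t)|\le1$ for every sequence $\mathbf t$. Proposition 1 gives Theorem 2 i).

### 5.3 Solvable Instances

Take $\delta^*$ and $c_*$ from Proposition 2 ii). After a shift by a multiple of $m$, the support of $\delta^*$ lies in $[m+1,K_0-m]$ for some multiple $K_0$ of $m$. Extend the restriction of $\delta^*$ to $[1,K_0]$ periodically.

For a large integer $N\equiv1\pmod D$ and an integer $R\ge1$, set
$$
\rho=\theta^{N/d},\qquad t_l=2\pi N\mu_{l\bmod m}+\rho\,\delta^*_l,\qquad 1\le l\le RK_0 .
$$
Then $S_l=\{l\bmod m\}$ and every level equals $N$. So there is a single block, and $\Xi=\mathcal X=0$. A window of length at most $m$ meets the support of at most one copy of $\delta^*$. Proposition 3 ii) therefore gives
$$
\mathcal E\le2-Rc_*\theta^{14N/d}.
$$

With a constant $C'$ independent of $N$ and $R$, we have
$$
W_l\le C'\big(\theta^{N\min_i\mu_i/\mu_*}+\theta^{2N}\big).
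$$
By (7) and $d>14$, this is negligible compared with $\theta^{N(1+14/d)}$ as $N\to\infty$. Hence, for $N$ large enough, (10) gives
$$
\tfrac12\log|\Gamma(\mathbf t)|\ge\tfrac12\,\varepsilon c_*R\,\theta^{N(1+14/d)}-2\varepsilon\theta^N\qquad\text{for every }R\ge1 .
$$
The right-hand side is positive for large $R$. So $|\Gamma(\mathbf t)|>1$, and Proposition 1 gives Theorem 2 ii).

### 5.4 Constant Gains

The transfer function from $u$ to $\sigma$ is
$$
G(s)=\frac2s-\frac1{s+\Lambda}-\varepsilon\hat g(s),
$$
where $\hat g$ is the Laplace transform of $g$. Since $g(0)=0$, the function $(s+\Lambda)\hat g(s)$ is the Laplace transform of $g'+\Lambda g$. Its modulus is at most $(1+\Lambda)C_1$ for $\operatorname{Re}s\ge0$. Therefore
$$
\operatorname{Re}\big[(s+\Lambda)G(s)\big]\ge1+\operatorname{Re}\frac{2\Lambda}s-\frac12\ge\frac12\qquad\text{for }\operatorname{Re}s\ge0,\ s\ne0. \tag{13}
$$

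The characteristic polynomial of $A_0+vB$ is $s\det(s\,\mathrm{Id}-A)\,(1+vG(s))$. At $s=0$ it equals $2v\det(-A)\neq0$. Any other root with $\operatorname{Re}s\ge0$ would satisfy $(s+\Lambda)G(s)=-(s+\Lambda)/v$, which contradicts (13). This proves iii), and completes the proof of Theorem 2. $\square$

**Remark 2.** Inequality (13) is Popov's condition [15]. So every system constructed here is globally asymptotically stable for every *time-invariant* nonlinearity in a sector $[1/k,k]$. Moreover, $\varepsilon$ can be taken arbitrarily small without changing $A$ and $b$. Undecidability therefore occurs arbitrarily close to the second-order transfer function $(s+2\Lambda)/(s(s+\Lambda))$.

## 6 Consequences for Common Lyapunov Functions

We use the decidability of the first-order theory of the real field [18].

**Proof of Corollary 1.** A locally Lipschitz function $V$ is non-increasing along $\dot x=Mx$ if and only if
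$$
\limsup_{h\downarrow0}\frac{V(x+hMx)-V(x)}{h}\le0\quad\text{for all }x.
$$
Fix a bound on the number and the degrees of the polynomials that describe the graph of $V$. The existence of a function as in the corollary, within this bound, is then a first-order sentence. So the vectors $c$ for which such a function exists are recursively enumerable.

Such a function implies uniform stability of $\{A_0,B\}$, so it never exists for a solvable instance. If it existed for every unsolvable instance, the unsolvable instances would be recursively enumerable, which is false. Hence it fails to exist for some unsolvable instance, and Theorem 2 i) applies to that instance. $\square$

**Proof of Corollary 2.** Suppose that a computable integer $k(c)\ge1$ bounds $k^*(c)$ whenever the latter is finite. Then absolute stability is equivalent to GUES of (2) for the single value $k=k(c)+1$.

By [11], this holds if and only if some positive definite homogeneous polynomial has strictly negative derivative along both extreme modes, away from the origin. For each degree, this condition is decidable. The absolutely stable systems would thus be recursively enumerable, contrary to Theorem 1. $\square$

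## A Proof of Proposition 1

The proof uses an extremal norm and a first variation. Both are standard in the variational approach to absolute stability [2, 16].

**The case $|\Gamma|\le1$.** Let $\mathcal S$ be the semigroup generated by $\Pi$ and the matrices $e^{tA_0}$, $t\ge0$. A point of $\mathcal Se_0$ satisfies $|\xi|\le1$ and $z=\sum_jw_je^{(T-T_j)A}b$ for some $T\ge T_K$. All sums of consecutive $w_j$ have modulus at most $2$, so $\|z\|\le2\int_0^\infty\|Ae^{sA}b\|\,ds$.

The vectors $x$ for which $\mathcal Sx$ is bounded form an $\mathcal S$-invariant subspace. It contains $e_0$, and hence $\bar b=(e_0-\Pi e_0)/2$. The pair $(A_0,\bar b)$ is controllable, because $(A,b)$ is controllable and $A$ is invertible. So this subspace is the whole space, and
$$
\|x\|_*=\sup_{S\in\mathcal S}\|Sx\|
$$
is a norm.

By (3), this norm is non-increasing along $B$ as well as along $A_0$. By the Lie–Trotter formula and approximation by step functions, it is non-increasing along (2) for every bounded measurable $v\ge0$. The same holds for every switching between $A_0$ and $B$. Thus $\{A_0,B\}$ is uniformly stable.

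Fix $k\ge1$ and a large $T$. Suppose that a trajectory of (2) satisfies $\|x(T)\|_*=\|x(0)\|_*=1$. Choose a row vector $p(T)$ of dual norm $1$ with $p(T)x(T)=1$, and let $\dot p=-p(A_0+vB)$.

The gain $v$ maximizes $p(T)x(T)$ among all bounded nonnegative gains. Since $v\ge1/k$, it is an interior point of that set in $L^\infty$. So the first variation vanishes:
$$
\big(p(t)\bar b\big)\,\sigma(t)=0\qquad\text{for all }t\in[0,T].
$$

If $\sigma$ is not identically zero, then $p\bar b=0$ on an interval. On that interval $\dot p=-pA_0$, and controllability forces $p=0$, which is impossible. Hence $\sigma\equiv0$. Then $z(T)=e^{TA}z(0)$ and $2\xi(T)=c^Tz(T)$. This gives $\|x(T)\|_*\le C\|e^{TA}\|<1$ for large $T$, a contradiction.

So $\|x(T)\|_*<1$ whenever $\|x(0)\|_*=1$. The set of gains with values in $[1/k,k]$ is weak-$*$ compact, and $x(T)$ depends continuously on the gain and on $x(0)$. The contraction is therefore uniform, and (2) is GUES.

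**The case $|\Gamma(\mathbf t)|>1$.** Let $S$ be the matrix product that defines $\Gamma(\mathbf t)$. As $T\to\infty$, the matrix $e^{TA_0}S$ tends to $e_0e_0^TS$, which has the eigenvalue $\Gamma(\mathbf t)$. Fix $T$ such that $e^{TA_0}S$ has spectral radius greater than $1$.

As $k\to\infty$, we have
$$
e^{t(A_0+B/k)}\to e^{tA_0},\qquad e^{k^{-1/2}(A_0+kB)}\to\Pi .
$$
The second limit follows from (3) and the variation of constants formula, since $e^{sB}$ is bounded for $s\ge0$.

Substitute these approximations in $e^{TA_0}S$. For large $k$ we obtain the monodromy matrix of a periodic gain with values in $\{1/k,k\}$, and its spectral radius exceeds $1$. Replacing $\Pi$ instead by $e^{sB}$ with $s$ large shows that $\{A_0,B\}$ is not uniformly stable. $\square$

## References

[1] M. A. Aizerman and F. R. Gantmacher, *Absolute Stability of Regulator Systems*, Holden-Day, 1964.

[2] N. E. Barabanov, Absolute characteristic exponent of a class of linear nonstationary systems of differential equations, *Siberian Math. J.* 29 (1988).

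[3] V. D. Blondel and J. N. Tsitsiklis, The boundedness of all products of a pair of matrices is undecidable, *Systems Control Lett.* 41 (2000), 135–140.

[4] J. Bochi and I. D. Morris, A Poincaré–Bendixson theorem for Bebutov shifts and applications to switched systems, arXiv:2601.05863.

[5] U. Boscain, Stability of planar switched systems: the linear single input case, *SIAM J. Control Optim.* 41 (2002).

[6] J. Cassaigne, V. Halava, T. Harju and F. Nicolas, Tighter undecidability bounds for matrix mortality, zero-in-the-corner problems, and more, arXiv:1404.0644.

[7] L. Gurvits and A. Olshevsky, On the NP-hardness of checking matrix polytope stability and continuous-time switching stability, *IEEE Trans. Automat. Control* 54 (2009).

[8] M. Korda, Lyapunov stability of polynomial vector fields is undecidable, arXiv:2609.22058.

[9] A. I. Lur'e and V. N. Postnikov, On the theory of stability of control systems, *Prikl. Mat. Mekh.* 8 (1944).

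[10] M. Margaliot and G. Langholz, Necessary and sufficient conditions for absolute stability: the case of second-order systems, *IEEE Trans. Circuits Syst. I* 50 (2003).

[11] P. Mason, U. Boscain and Y. Chitour, Common polynomial Lyapunov functions for linear switched systems, *SIAM J. Control Optim.* 45 (2006); arXiv:math/0403209.

[12] P. Mason, Y. Chitour and M. Sigalotti, On universal classes of Lyapunov functions for linear switched systems, arXiv:2208.09179.

[13] A. P. Molchanov and Ye. S. Pyatnitskiy, Criteria of asymptotic stability of differential and difference inclusions encountered in control theory, *Systems Control Lett.* 13 (1989).

[14] I. D. Morris, Stability with respect to periodic switching laws does not imply global stability under arbitrary switching, arXiv:2510.08074.

[15] V. M. Popov, Absolute stability of nonlinear systems of automatic control, *Automat. Remote Control* 22 (1961).

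[16] Ye. S. Pyatnitskiy and L. B. Rapoport, Criteria of asymptotic stability of differential inclusions and periodic motions of time-varying nonlinear control systems, *IEEE Trans. Circuits Syst. I* 43 (1996).

[17] I. O. Shevchenko, J. Liu and X. Liu, Global asymptotic stability of homogeneous polynomial vector fields is undecidable, arXiv:2610.12434.

[18] A. Tarski, *A Decision Method for Elementary Algebra and Geometry*, University of California Press, 1951.
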